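\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{para}[lemma]{}
\newtheorem*{warning}{Warning}
\theoremstyle{remark}
\newtheorem{qn}[lemma]{Question}
\newtheorem{claim}{Claim}[lemma]
\numberwithin{equation}{lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbf{A}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sEnd}{\mathcal{E}\mathit{nd}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\CH}{\operatorname{CH}}
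\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\tr}{\operatorname{tr}}

\title[The structure sheaf of regular families]{On the cohomology of the
structure sheaf of regular families in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Koll\'ar's vanishing $R^if_*\sO_Y=0$, $i>0$, for rationally connected
fibrations in mixed characteristic. For a flat projective family with regular
total space, we prove it whenever the zero-cycles of degree zero on the generic
fiber are rationally trivial over all $C_1$ fields.

Our method settles the problem in relative dimension at most two. In arbitrary
dimension it applies to homogeneous spaces of linear algebraic groups with
arbitrary stabilizers, to fields of invariants, and to towers of fibrations in
homogeneous spaces and rational surfaces. No condition is imposed on the residue
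characteristic, the ramification, or the special fibers.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Overview}
Let $f\colon Y\to S$ be a surjective morphism of smooth projective complex
varieties with rationally connected general fiber. A theorem of Koll\'ar
\cite[Thm.~7.1]{Kol86} gives $Rf_*\sO_Y=\sO_S$, however bad the special fibers
are. The proof rests on Hodge theory, and it leaves open the following arithmetic
counterpart.

By a \emph{regular family} we mean a flat projective morphism $f\colon Y\to S$
such that $Y$ is regular, $S$ is an integral noetherian scheme whose function
field $K$ has characteristic zero, and the generic fiber $X=Y_K$ is geometrically
connected. The basic example is a regular projective model, over the ring of
integers of a $p$-adic field, of a smooth projective variety.

\begin{qn}\label{qn:main}
Let $f\colon Y\to S$ be a regular family with rationally connected generic fiber.
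Is the natural map $\sO_S\to Rf_*\sO_Y$ an isomorphism?
\end{qn}

For smooth $f$, this asks whether the reductions of a rationally connected variety
satisfy $H^i(Y_s,\sO)=0$ for $i>0$. These reductions are rationally chain
connected, but that alone does not suffice: Waldron and Witaszek \cite{WW26} have
constructed a smooth Fano fourfold in characteristic $2$ with $H^1(\sO)\neq0$.

The usual tool is the decomposition of the diagonal of Bloch and Srinivas
\cite{BS83}. Some multiple $N\cdot[\Delta_X]$ decomposes, and if $f$ is smooth one
sees by specialization that $N$ kills $H^i(Y_s,\sO)$ for $i>0$. This says nothing
when the residue characteristic divides $N$. If $f$ is not smooth there is a
second difficulty. Regularity is lost under ramified base change, so one cannot
simplify $X$ by enlarging $K$. The question is therefore not formal even for
geometrically rational $X$.

\subsection{Zero-cycles over $C_1$ fields}
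We show that it is enough to decompose the diagonal over certain very large
transcendental extensions of $K$. Write $A_0(X)$ for the kernel of
$\deg\colon\CH_0(X)\to\Z$.

\begin{thm}[see \ref{para:proofs}]\label{thm:intro-C1}
Let $f\colon Y\to S$ be a regular family with generic fiber $X$. Assume that
$\chi(X,\sO_X)=1$ and that $A_0(X_E)=0$ for every $C_1$ field $E\supset K$. Then
$\sO_S\xrightarrow{\simeq}Rf_*\sO_Y$.
\end{thm}

Whether rationally connected varieties have trivial $R$-equivalence and trivial
$A_0$ over $C_1$ fields is a well-known problem, see \cite{CT11}. By the theorem, a
positive solution would answer Question \ref{qn:main} in full. Without it, we
obtain the following.

\begin{thm}[see \ref{para:proofs}]\label{thm:intro-main}
Let $f\colon Y\to S$ be a regular family with generic fiber $X$. Assume that there
are dominant rational maps of geometrically integral $K$-varieties
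\[
X_r\dashrightarrow X_{r-1}\dashrightarrow\cdots\dashrightarrow X_0=\Spec K
\qquad\text{and}\qquad X_r\dashrightarrow X
\]
with the following properties.
\begin{enumerate}
\item The generic fiber of each $X_j\dashrightarrow X_{j-1}$ is birational either
to a homogeneous space of a connected linear algebraic group, or to a
geometrically rational surface.
\item The generic fiber of $X_r\dashrightarrow X$ is rationally connected (for
example, this map is birational).
\end{enumerate}
Then $\sO_S\xrightarrow{\simeq}Rf_*\sO_Y$. In particular, $H^i(Y_s,\sO_{Y_s})=0$
for all $i>0$ and all $s\in S$.
\end{thm}

The homogeneous spaces in (1) need not have a rational point, and their
stabilizers may be disconnected. The fibers $Y_s$ may be non-reduced, and the
residue fields may be imperfect.

The proofs use the groups $H^i(F)=\varinjlim H^i(T,\sO_T)$, where $T$ runs through
the projective models of a field $F$ over the base. Two facts about these groups
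are combined.
\begin{enumerate}
\item[(a)] A class in $H^i(Y,\sO_Y)$ defines homomorphisms $\CH_0(X_F)\to H^i(F)$,
natural in $F$. We construct them from traces of endomorphisms of perfect
complexes. The main point is that sheaves supported in special fibers do not
contribute, see Theorem \ref{thm:vertical}.
\item[(b)] If $\chi(W,\sO_W)=1$, then $H^i(F)\to H^i(F(W))$ is injective, whatever
the index of $W$.
\end{enumerate}
By (b) we may adjoin points of all rationally connected varieties without losing
cohomology classes. This removes the obstructions to decomposing the diagonal
which come from Brauer classes or from torsors under connected linear groups.
Resolution of singularities is used only over fields of characteristic zero.

\subsection{Applications}

\subsubsection{Families of curves and surfaces}
In low dimension the answer is complete.

\begin{cor}[see Corollary \ref{cor:low}]
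Question \ref{qn:main} has a positive answer if $\dim X\le2$.
\end{cor}

\subsubsection{Good reduction}
For smooth families the hypothesis of Theorem \ref{thm:intro-main} only has to be
checked over an algebraic closure.

\begin{cor}[see Corollary \ref{cor:smooth} and \S\ref{sec:examples}]
Let $Y$ be smooth and projective over a discrete valuation ring with fraction
field $K$ of characteristic zero and residue field $k$. Assume that
$Y_{\overline K}$ is stably birational to one of the following:
\begin{enumerate}
\item a conic bundle, a quadric bundle of positive relative dimension, or a del
Pezzo surface fibration over a rational variety;
\item a quotient $V/G$, where $V$ is a representation of a linear algebraic group
$G$, for instance of a finite group.
\end{enumerate}
Then $H^i(Y_k,\sO)=0$ for all $i>0$.
\end{cor}

\subsection{Relationship with earlier work}
Berthelot, Esnault and R\"ulling \cite{BER12} proved that the special fiber of a
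regular model over a $p$-adic ring has $H^i(Y_k,W\sO)\otimes\Q=0$ whenever
$H^i(X,\sO_X)=0$. Question \ref{qn:main} concerns the torsion which this statement
does not see. The same is true of the vanishing for fibrations in characteristic
$p$ in \cite{CR12}.

Integral results are known for birational morphisms, by Chatzistamatiou and
R\"ulling \cite{CR11}, \cite{CR15} and by Amazeen \cite{Ama26}. The principle that
a correspondence which does not dominate the target acts trivially on the
cohomology of $\sO$ is taken from \cite{CR11}. Theorem \ref{thm:vertical} is a
version of it for sheaves over a singular base. Groups closely related to our
$H^i(F)$ are studied by Merici, R\"ulling and Saito \cite{MRS26}, using rigid
geometry.

The use of Euler characteristics in place of degrees of closed points is in the
spirit of \cite{ELW15}. Constructing large fields by repeatedly adjoining generic
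points is a method of Merkurjev, see also \cite{CTM04}. For surfaces we rely on
the work of Bloch \cite{Blo81} and Colliot-Th\'el\`ene \cite{CT83} on zero-cycles.

\begin{warning}
We do not answer Question \ref{qn:main} for all rationally connected varieties,
nor for all geometrically rational varieties of dimension at least three. We also
do not treat non-flat morphisms or generic fibers of positive characteristic.
\end{warning}

\subsection{Organization of the paper}
In \S\ref{sec:pre} we define the groups $H^i(F)$ and collect the properties of
traces. The vanishing theorem for vertical sheaves is proved in
\S\ref{sec:vertical}, and it is used in \S\ref{sec:action} to evaluate cohomology
classes on zero-cycles. In \S\ref{sec:acyclic} we introduce acyclic varieties and
give a criterion for acyclicity, which is applied to homogeneous spaces in
\S\ref{sec:hom}. The results stated above are deduced in \S\ref{sec:appl}, and
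\S\ref{sec:examples} contains examples.

\section{Preliminaries}\label{sec:pre}

\subsection{Notations and conventions}
Until the end of \S\ref{sec:hom} we fix a noetherian domain $R$ of characteristic
zero. All fields contain $R$, and all morphisms are over $R$.

A \emph{variety} is a geometrically integral separated scheme of finite type over
a field. It is \emph{rationally connected} if the smooth projective varieties
birational to it are rationally connected over an algebraic closure. A smooth
projective rationally connected variety has $\chi(\sO)=1$, by
\cite[IV, 3.8]{Kol96} and Hodge symmetry. If $\pi\colon X'\to X$ is a birational
morphism of smooth projective schemes over a field of characteristic zero, then
$R\pi_*\sO_{X'}=\sO_X$, and $\pi_*\colon\CH_0(X')\to\CH_0(X)$ is bijective
\cite[Ex.~16.1.11]{Ful98}. We denote by $G_0(X)$ the Grothendieck group of
coherent sheaves on $X$.

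\subsection{Models}

\begin{para}\label{para:models}
A \emph{model} of a field $F$ is an integral projective $R$-scheme $T$ together
with a dominant morphism $\Spec F\to T$. Thus the function field of $T$ is a
subfield of $F$, and every subfield which is finitely generated over
$\operatorname{Frac}R$ arises in this way.

There is at most one morphism from one model to another. If it exists, we say that
the first model \emph{dominates} the second. Any two models are dominated by a
third, namely the closure of the image of $\Spec F$ in their product. We set
\[
H^i(F):=\varinjlim_T H^i(T,\sO_T).
\]
If $F\subset E$, a model of $F$ is also a model of $E$. This makes $H^i$ a functor
on fields, and it commutes with filtered unions.
\end{para}

\begin{para}
Let $X$ be a projective $F$-scheme. A \emph{flat model} of $X$ is a flat projective
morphism $p\colon\sX\to T$ to a model of $F$, together with an identification
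$\sX\times_T\Spec F=X$. If $X$ is integral, then so is $\sX$ by flatness, and $\sX$
is a model of the function field $F(X)$.
\end{para}

\begin{lemma}\label{lem:cofinal}
Let $X$ be an integral smooth projective $F$-scheme. Let $T_0$ be a model of $F$
and $Z$ a model of $F(X)$. Then there are a birational morphism $X'\to X$, with
$X'$ smooth and projective, and a flat model $\sX'\to T$ of $X'$, such that $T$
dominates $T_0$ and $\sX'$ dominates $Z$.
\end{lemma}

\begin{proof}
By Hironaka's theorem we can choose $X'$ so that the rational map
$X'\dashrightarrow Z_F$ is a morphism. Then $X'$ embeds into $(\P^n\times Z)_F$ for
some $n$. This gives an $F$-point of
$\operatorname{Hilb}(\P^n\times Z/R)\times T_0$. Let $T$ be the closure of its
image, and let $\sX'$ be the pullback of the universal family to $T$.
\end{proof}

\subsection{A recollection on traces}

\begin{para}\label{para:trace}
Let $T$ be an integral projective $R$-scheme and $p\colon\sX\to T$ a projective
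morphism. A bounded complex $\sK$ of coherent sheaves on $\sX$ is
\emph{$T$-perfect} if it has finite Tor-dimension over $T$. This property is
preserved by proper direct images over $T$. In particular $Rp_*\sK$ is a perfect
complex \cite[III, 4.8]{SGA6}. We denote its rank by $\chi(\sK)$.

A class $\alpha\in H^i(\sX,\sO_\sX)$ is a morphism $\sO_\sX\to\sO_\sX[i]$ in the
derived category. Tensoring it with $\sK$ and applying $Rp_*$ gives a morphism
$Rp_*\sK\to Rp_*\sK[i]$. We write
\[
\tr(\alpha,\sK)\in H^i(T,\sO_T)
\]
for its image under the trace $R\sEnd(Rp_*\sK)\to\sO_T$. This class is additive in
$\alpha$, and it has the following properties.
\begin{enumerate}
\item[(T1)] It is additive on short exact sequences of $T$-perfect complexes.
\item[(T2)] If $p$ is flat, it is compatible with derived pullback along any
morphism $T'\to T$.
\item[(T3)] $\tr(p^*\beta,\sK)=\chi(\sK)\cdot\beta$, for $\beta\in H^i(T,\sO_T)$.
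\item[(T4)] $\tr(\alpha,\sK\otimes p^*L)=\tr(\alpha,\sK)$, for a line bundle $L$ on
$T$.
\item[(T5)] $\tr(\pi^*\alpha,\sK')=\tr(\alpha,R\pi_*\sK')$, for a morphism
$\pi\colon\sX'\to\sX$ of projective $T$-schemes and a $T$-perfect complex $\sK'$ on
$\sX'$.
\end{enumerate}
Properties (T2)--(T5) follow from base change and the projection formula. For
(T1), view a short exact sequence as a filtered complex. Tensoring with $\alpha$
and applying $Rp_*$ gives a morphism in the filtered derived category, and for
such morphisms the trace is the sum of the traces on the graded pieces
\cite[V, 3.7]{Ill71}.

We use the same letter $\alpha$ for the pullback of $\alpha$ to any base change of
$\sX$.
\end{para}

\section{Traces on vertical sheaves}\label{sec:vertical}

In this section $T$ is an integral projective $R$-scheme, $p\colon\sX\to T$ is flat
and projective, and $\alpha\in H^i(\sX,\sO_\sX)$. We fix a closed embedding
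$\sX\subset\P^n_T$.

\begin{para}\label{para:vertical}
We call a coherent sheaf $\sQ$ on $\sX$ \emph{vertical} if it vanishes on the
generic fiber of $p$ and has Tor-dimension at most $1$ over $T$.

Write such a sheaf as a quotient of a vector bundle $\sF_0$, with kernel $\sF_1$.
Both $\sF_0$ and $\sF_1$ are flat over $T$. Let $T'\to T$ be dominant, with $T'$
integral. The pullback of $\sF_1\to\sF_0$ to $\sX_{T'}$ is a map of $T'$-flat
sheaves which is bijective on the generic fiber, so it is injective. Hence
$\sQ_{T'}$ is vertical and coincides with the derived pullback of $\sQ$. By (T2),
the class $\tr(\alpha,\sQ)$ pulls back to $\tr(\alpha,\sQ_{T'})$.
\end{para}

\begin{thm}\label{thm:vertical}
Let $\sQ$ be a vertical sheaf. Then there is a projective birational morphism
$T'\to T$, with $T'$ integral, such that $\tr(\alpha,\sQ)$ maps to zero in
$H^i(T',\sO_{T'})$.
\end{thm}

The proof is given in \ref{proof:vertical}, after two lemmas.

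\begin{lemma}\label{lem:divisor}
Let $\iota\colon D\hookrightarrow T$ be an effective Cartier divisor, and let $\sQ$
be a coherent sheaf on $\sX_D$ which is flat over $D$. Then $\sQ$ is vertical and
$\tr(\alpha,\sQ)=0$.
\end{lemma}

\begin{proof}
The first assertion holds since $\sO_D$ has Tor-dimension at most $1$ over $T$. The
Koszul complex on the $l$-th powers of the coordinates of $\P^n$ is an exact
complex of vector bundles. Tensoring it with $\sQ$ gives an exact sequence
\[
0\to\sQ\to\sQ(l)^{\oplus(n+1)}\to\cdots\to\sQ((n+1)l)\to0,
\]
in which all terms and all kernels are flat over $D$. Take $l\gg0$. By (T1) we are
reduced to the case where $Rp_*\sQ=\iota_*M$, for a vector bundle $M$ on $D$.

In this case the endomorphism defined by $\alpha$ has the form $\iota_*u$, where
$u\in H^i(D,\sEnd_D(M))$ is defined by $\alpha_{|\sX_D}$. The map
$u\mapsto\tr(\iota_*u)$ is induced by the composition
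\[
\iota_*\sEnd_D(M)\to R\sEnd_T(\iota_*M)\xrightarrow{\tr}\sO_T
\]
in the derived category of $T$. Its source and target are sheaves in degree zero,
so it is a map of sheaves. It vanishes because the source is torsion and $T$ is
integral.
\end{proof}

We order polynomials by their values at large integers.

\begin{lemma}\label{lem:well-order}
Fix integers $n$, $m$ and $N$. The Hilbert polynomials of the coherent quotients of
$\sO_{\P^n_k}(-m)^{\oplus N}$, for all fields $k$ of any characteristic, form a
well-ordered set.
\end{lemma}

\begin{proof}
We may assume $m=0$. Filtering by cyclic subquotients, we see that each such
polynomial is a sum of $N$ Hilbert polynomials of closed subschemes of $\P^n_k$. A
sum of finitely many well-ordered subsets of a totally ordered abelian group is
well-ordered. Thus we may assume $N=1$.

By Macaulay's theorem \cite{Mac27}, every homogeneous ideal has the same Hilbert
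function as a lexicographic ideal. The latter is monomial, so we may regard it as
an ideal over $\Q$. In each degree the lexicographic segments are totally ordered
by inclusion. A strictly decreasing sequence of Hilbert polynomials would therefore
give a strictly increasing sequence of ideal sheaves on $\P^n_\Q$, which is
impossible.
\end{proof}

\begin{para}\label{proof:vertical}\emph{Proof of Theorem \ref{thm:vertical}.}
Choose $m$ and $N$ such that every fiber $\sQ_t$, $t\in T$, is a quotient of
$\sO(-m)^{\oplus N}$. These fibers have finitely many Hilbert polynomials. Let
$P=P(\sQ)$ be the largest one. Keeping $n$, $m$, $N$ fixed, we argue by induction on
$P$, as Lemma \ref{lem:well-order} allows. If $P=0$, then $\sQ=0$. So assume
$P\ne0$.

We use the flattening stratification \cite[Thm.~5.13]{Nit05}. It provides a
subscheme $D\subset T$ such that a morphism $Z\to T$ factors through $D$ if and only
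if $\sQ_Z$ is flat over $Z$ with Hilbert polynomial $P$. The subscheme $D$ is closed
because $P$ is maximal, and it does not contain the generic point because $P\neq0$.
Its formation commutes with base change. By \ref{para:vertical} we may replace $T$
by its blow-up along $D$, which does not change $P$. Thus we can assume that the
ideal $I$ of $D$ is invertible. Consider the exact sequence
\begin{equation}\label{eq:IQ}
0\to I\sQ\to\sQ\to\sQ_D\to0.
\end{equation}
Lemma \ref{lem:divisor} applies to $\sQ_D$. The long exact Tor sequence then shows
that $I\sQ$ is vertical. Since $I\otimes\sQ\to I\sQ$ is surjective, each fiber
$(I\sQ)_t$ is a quotient of $\sQ_t$.

\begin{claim}
We have $P(I\sQ)<P$.
\end{claim}

Suppose that $(I\sQ)_t$ has Hilbert polynomial at least $P$. Then $t\in D$, and the
surjection $\sQ_t\to(I\sQ)_t$ is bijective. Let $(A,\fm)$ be the local ring of $T$
at $t$, and let $b\in\fm$ generate $I_t$. We restrict $\sQ$ to $\sX_A$. The
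bijection just obtained is
\begin{equation}\label{eq:b}
b\colon\sQ/\fm\sQ\xrightarrow{\simeq}b\sQ/\fm b\sQ.
\end{equation}
Set $A'=A/\fm b$ and $\sQ'=\sQ\otimes_AA'$. The ideal $J=bA'$ has square zero and is
isomorphic to $A/\fm$. The sheaf $\sQ'/J\sQ'=\sQ/b\sQ$ is flat over $A'/J=A/b$, and
\eqref{eq:b} says that $J\otimes\sQ'\to\sQ'$ is injective. By the local criterion of
flatness, $\sQ'$ is flat over $A'$. Hence $\Spec A'\to T$ factors through $D$, that
is, $b\in\fm b$. This contradicts $b\ne0$ and proves the claim.

By (T1), \eqref{eq:IQ} and Lemma \ref{lem:divisor} we have
$\tr(\alpha,\sQ)=\tr(\alpha,I\sQ)$. The theorem follows by induction.\qed
\end{para}

\section{Evaluation on zero-cycles}\label{sec:action}

Let $X$ be a projective $F$-scheme with a flat model $p\colon\sX\to T$, and let
$\alpha\in H^i(\sX,\sO_\sX)$.

\begin{prop}\label{prop:tau}
For every extension $E/F$ there is a unique homomorphism
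\[
\tau_\alpha\colon G_0(X_E)\to H^i(E)
\]
with the following property. If $T'$ is a model of $E$ dominating $T$ and $\sK$ is a
$T'$-perfect complex on $\sX_{T'}$, then $\tau_\alpha([\sK_E])$ is the image of
$\tr(\alpha,\sK)$.
\end{prop}

\begin{proof}
Let $\sG$ be a coherent sheaf on $X_E$. Writing it as a quotient of some
$\sO(-m)^{\oplus N}$, we obtain an $E$-point of a Quot scheme of $\sX/T$. The closure
of its image is a model $T'$ of $E$ dominating $T$, and $\sX_{T'}$ carries a $T'$-flat
coherent sheaf $\sG'$ with $\sG'_E=\sG$. We must define $\tau_\alpha(\sG)$ to be the
image of $\tr(\alpha,\sG')$. This proves uniqueness.

We check that the result is independent of the choices. Let $\sG''$ be another flat
extension of $\sG$. By (T2) we may enlarge the models. So we can assume that $\sG'$
and $\sG''$ are defined over the same $T'$, and that the isomorphism
$\sG'_E\cong\sG''_E$ is defined over the function field of $T'$. By flatness, $\sG'$
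and $\sG''$ are then subsheaves of the direct image of their common generic fiber.
The coherent sheaf $(\sG'+\sG'')/\sG''$ is killed by a nonzero ideal
$I\subset\sO_{T'}$. As $T'$ has an ample line bundle, we may take $I$ invertible.
Then $I\otimes\sG'=I\sG'$ is contained in $\sG''$, and the quotient is vertical. By
(T1) and (T4),
\[
\tr(\alpha,\sG'')-\tr(\alpha,\sG')=\tr(\alpha,\sG''/I\sG').
\]
The right hand side vanishes in $H^i(E)$ by Theorem \ref{thm:vertical}.

Next let $\sG\to\sG_1$ be a surjection. Using a Quot scheme of $\sG'$ and enlarging
$T'$, we extend it to a surjection from $\sG'$ onto a $T'$-flat sheaf. The kernel is
also $T'$-flat. By (T1), the function $\tau_\alpha$ is therefore additive, and it
factors through $G_0(X_E)$.

Finally let $\sK$ be $T'$-perfect. Resolve it by vector bundles and truncate the
resolution far to the left. Since $p$ is flat, this gives a bounded complex of
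$T'$-flat coherent sheaves which is quasi-isomorphic to $\sK$. The formula for
$\tau_\alpha([\sK_E])$ now follows from (T1).
\end{proof}

\begin{cor}\label{cor:tau}
The maps $\tau_\alpha$ have the following properties.
\begin{enumerate}
\item They are compatible with extensions of $E$.
\item If $\alpha=p^*\beta$, then $\tau_\alpha([\sG])=\chi(X_E,\sG)\cdot\beta$.
\item Let $\pi\colon X'\to X$ be a morphism of projective $F$-schemes which extends
to a $T$-morphism of flat models. Then $\tau_{\pi^*\alpha}=\tau_\alpha\circ\pi_*$.
\item For $x\in X(E)$, let $\alpha(x)\in H^i(E)$ be the restriction of $\alpha$ to
the closure of the image of $x$ in $\sX$. Then $\tau_\alpha([\sO_x])=\alpha(x)$.
\item If $x,y\in X(E)$ have the same class in $\CH_0(X_E)$, then
$\alpha(x)=\alpha(y)$.
\end{enumerate}
\end{cor}

\begin{proof}
Statement (1) is clear from the construction. Statements (2) and (3) follow from
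(T3) and (T5). For (4), let $T'\subset\sX$ be the closure of the image of $x$. It is
a model of $E$, and $x$ extends to a section $s$ of $\sX_{T'}\to T'$. By (T5) and
(T3) we have $\tr(\alpha,s_*\sO_{T'})=s^*\alpha$. Finally, (5) follows from (4),
because $[z]\mapsto[\sO_z]$ defines a homomorphism $\CH_0(X_E)\to G_0(X_E)$, see
\cite[Ex.~15.1.5]{Ful98}.
\end{proof}

\section{Acyclic varieties}\label{sec:acyclic}

\subsection{Definition and basic properties}

\begin{lemma}\label{lem:inj}
Let $W$ be an integral smooth projective $F$-scheme. Then the kernel of
$H^i(F)\to H^i(F(W))$ is killed by $\chi(W,\sO_W)$. In particular:
\begin{enumerate}
\item the map is injective if $W$ is a rationally connected variety;
\item for a finite extension $F'/F$, the kernel of $H^i(F)\to H^i(F')$ is killed by
$[F':F]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta$ lie in the kernel. By Lemma \ref{lem:cofinal} we may modify $W$
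birationally so that it has a flat model $p\colon\mathcal{W}\to T$ with $\beta$
defined on $T$ and $p^*\beta=0$. This does not change $\chi(W,\sO_W)$. Now (T3) gives
$\chi(W,\sO_W)\cdot\beta=\tr(p^*\beta,\sO_{\mathcal W})=0$.
\end{proof}

\begin{defn}
An $F$-variety $X$ is \emph{acyclic} if $H^i(F)\to H^i(F(X))$ is bijective for all
$i\ge0$.
\end{defn}

This depends only on the function field of $X$. We denote by
\[
q_1^*,\,q_2^*\colon H^i(F(X))\to H^i(F(X\times X))
\]
the maps induced by the two projections.

\begin{prop}\label{prop:two-points}
Let $X$ be a smooth projective $F$-variety with $\chi(X,\sO_X)=1$. Then $X$ is
acyclic if and only if $q_1^*=q_2^*$ for all $i$. In this case, for every flat model
$\sX\to T$ of $X$ and every $\alpha\in H^i(\sX,\sO_\sX)$, we have
\begin{equation}\label{eq:constant}
\alpha=\tau_\alpha([\sO_X])\quad\text{in }H^i(F(X)).
\end{equation}
\end{prop}

\begin{proof}
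The condition $q_1^*=q_2^*$ is clearly necessary. Assume that it holds. We first
prove \eqref{eq:constant}.

Set $E=F(X)$, and let $a\in H^i(E)$ be the class of $\alpha$. View $F(X\times X)$ as
the function field of $X_E$ by means of the first projection. Let $T'$ be a model of
$E$ which dominates $T$ and on which $a$ is defined. On the model $\sX_{T'}$ of
$F(X\times X)$, the pullback of $a$ represents $q_1^*\alpha$ and the pullback of
$\alpha$ represents $q_2^*\alpha$. These two classes agree on some larger model.

By Lemma \ref{lem:cofinal}, after enlarging $T'$, we find a smooth projective
$E$-variety $X'$, a flat model $p'\colon\sX'\to T'$ of it, and a birational
$T'$-morphism $\pi\colon\sX'\to\sX_{T'}$ such that $\pi^*\alpha=p'^*a$. We have
$R\pi_*\sO_{X'}=\sO_{X_E}$. Hence Corollary \ref{cor:tau}(3) and (2) yield
\[
\tau_\alpha([\sO_{X_E}])=\tau_{\pi^*\alpha}([\sO_{X'}])
=\chi(X',\sO_{X'})\cdot a=a.
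\]
By Corollary \ref{cor:tau}(1), this is \eqref{eq:constant}.

By Lemma \ref{lem:cofinal}, every class in $H^i(F(X))$ is defined on a flat model of
a smooth projective variety birational to $X$. Formula \eqref{eq:constant} for that
variety shows that the class comes from $H^i(F)$. Injectivity holds by Lemma
\ref{lem:inj}.
\end{proof}

\begin{cor}\label{cor:permanence}
\begin{enumerate}
\item Let $X\dashrightarrow B$ be a dominant rational map of $F$-varieties whose
generic fiber is an acyclic $F(B)$-variety. Then $X$ is acyclic if and only if $B$
is.
\item Let $X\dashrightarrow B$ be dominant with rationally connected generic fiber.
If $X$ is acyclic, then so is $B$.
\item Let $X$ and $W$ be rationally connected $F$-varieties. If $X_{F(W)}$ is acyclic
over $F(W)$, then $X$ is acyclic over $F$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1) and (2) consider the maps $H^i(F)\to H^i(F(B))\to H^i(F(X))$. The second map
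is bijective in case (1), and it is injective in case (2) by Lemma \ref{lem:inj}.

In case (3), the image of $q_1^*-q_2^*$ vanishes in $H^i(F(X\times X\times W))$.
Hence $q_1^*=q_2^*$ by Lemma \ref{lem:inj}, and Proposition \ref{prop:two-points}
applies.
\end{proof}

\subsection{Adjoining points of rationally connected varieties}
We say that a field $E$ is \emph{RC-closed} if every rationally connected
$E$-variety, projective or not, has a rational point.

\begin{lemma}\label{lem:closure}
\begin{enumerate}
\item Every field $F$ has an RC-closed extension $E$ such that $H^i(F)\to H^i(E)$ is
injective for all $i$.
\item An RC-closed field is $C_1$. In particular, it has cohomological dimension at
most $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose representatives $W_\lambda$ for the isomorphism classes of rationally
connected $F$-varieties. Let $F^+$ be the filtered union of the function fields of
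the finite products of distinct $W_\lambda$. These products are rationally
connected, so $H^i(F)\to H^i(F^+)$ is injective by Lemma \ref{lem:inj}. Each
$W_\lambda$ has an $F^+$-point. Set $F_0=F$, $F_{j+1}=F_j^+$ and $E=\bigcup_jF_j$. A
rationally connected $E$-variety descends to some $F_j$, and then it has a point over
$F_{j+1}$.

(2) Hogadi and Xu \cite{HX09} prove that over a field of characteristic zero, every
proper degeneration of rationally connected varieties contains a geometrically
irreducible rationally connected subvariety. This applies to any hypersurface of
degree at most $n$ in $\P^n$, since it lies in a pencil whose general member is a
smooth Fano variety. For the last assertion see \cite[II, \S3]{Ser94}.
\end{proof}

For an $F$-variety $X$, let $\delta_1,\delta_2\in X(F(X\times X))$ be the points
given by the two projections.

\begin{thm}\label{thm:criterion}
Let $X$ be a smooth projective $F$-variety with $\chi(X,\sO_X)=1$. Assume that
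$[\delta_1]=[\delta_2]$ in $\CH_0(X_E)$ for every RC-closed extension $E$ of
$F(X\times X)$. Then $X$ is acyclic.
\end{thm}

\begin{proof}
Let $\alpha\in H^i(F(X))$. The hypotheses are birationally invariant. By Lemma
\ref{lem:cofinal} we may therefore assume that $\alpha$ is defined on a flat model of
$X$. Choose $E\supset F(X\times X)$ as in Lemma \ref{lem:closure}(1). The image of
$q_j^*\alpha$ in $H^i(E)$ is $\alpha(\delta_j)$, and
$\alpha(\delta_1)=\alpha(\delta_2)$ by Corollary \ref{cor:tau}(5). Since
$H^i(F(X\times X))\to H^i(E)$ is injective, we get $q_1^*\alpha=q_2^*\alpha$. We
conclude by Proposition \ref{prop:two-points}.
\end{proof}

\begin{cor}\label{cor:surfaces}
Geometrically rational surfaces are acyclic.
\end{cor}

\begin{proof}
By \cite[Thm.~A]{CT83}, a smooth projective geometrically rational surface over a
perfect field of cohomological dimension at most $1$ has $A_0=0$. Now apply Lemma
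\ref{lem:closure}(2) and Theorem \ref{thm:criterion}.
\end{proof}

\section{Homogeneous spaces}\label{sec:hom}

In this section a \emph{homogeneous space} is a variety with an action of a connected
linear algebraic group which is transitive on geometric points. It is geometrically
unirational, hence rationally connected. By its \emph{stabilizer} we mean that of a
geometric point.

\begin{thm}\label{thm:hom}
Every homogeneous space is acyclic.
\end{thm}

We begin with connected stabilizers. The argument for tori in the next proof goes
back to \cite{CTS77}.

\begin{lemma}\label{lem:connected}
A homogeneous space with connected stabilizer is acyclic.
\end{lemma}

\begin{proof}
Let $U$ be such a space under the group $G$, and let $X$ be a smooth projective
compactification of $U$. By Theorem \ref{thm:criterion}, it suffices to join any two
points $x,y\in U(E)$ by a morphism $\P^1_E\to X_E$, when $E$ is RC-closed.

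The transporter $\{g\mid gx=y\}$ is a torsor under a connected linear group. It is
thus rationally connected and has an $E$-point $g$. Let $g=su$ be the Jordan
decomposition, and let $\Theta\subset G_E$ be a maximal torus containing $s$. Choose a
surjection from a permutation lattice onto the cocharacter lattice of $\Theta$. It
defines a surjection $\Theta'\to\Theta$ whose kernel is a torus, with $\Theta'$ open
in an affine space. The fiber over $s$ is rationally connected, so $s$ lifts to
$\Theta'(E)$.

A line in the affine space now gives a rational map
$\gamma\colon\A^1_E\dashrightarrow\Theta$ with $\gamma(0)=1$ and $\gamma(1)=s$. The
rational map $z\mapsto\gamma(z)\exp(z\log u)\,x$ extends to a morphism
$\P^1_E\to X_E$. It sends $0$ to $x$ and $1$ to $y$.
\end{proof}

\begin{lemma}\label{lem:devissage}
Let $H$ be a closed subgroup of a connected linear $F$-group $G$, and let $N\subset H$
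be a closed normal subgroup. Let $H/N\hookrightarrow G'$ be an embedding into a
connected linear $F$-group. Assume that, over all fields, the homogeneous spaces with
stabilizer $N$ are acyclic. Then $G/H$ is acyclic if and only if $G'/(H/N)$ is.
\end{lemma}

\begin{proof}
Consider the two projections
\[
G/H\longleftarrow(G\times G')/H\longrightarrow G'/(H/N).
\]
The generic fiber of the first is a torsor under $G'$, which is acyclic by Lemma
\ref{lem:connected}. The generic fiber of the second is homogeneous under $G$ with
stabilizer $N$. Apply Corollary \ref{cor:permanence}(1) twice.
\end{proof}

\begin{para}\emph{Proof of Theorem \ref{thm:hom}.}
Let $U$ be homogeneous under $G$. It acquires a rational point over $F(U)$. By
Corollary \ref{cor:permanence}(3) we may assume $U=G/H$. We treat four cases in turn,
each of them over all fields.

\emph{1st case: $H$ is finite and commutative.} Then $H$ embeds into a torus $G'$. The
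quotient $G'/H$ is a torus, hence acyclic by Lemma \ref{lem:connected}. Apply Lemma
\ref{lem:devissage} with $N=1$.

\emph{2nd case: $H$ is finite of prime power order.} We use induction on the order. If
$H\ne1$, its center $N$ is nontrivial. Embed $H/N$ into $\GL_n$ and apply Lemma
\ref{lem:devissage}. Its assumption on $N$ holds by the first case.

\emph{3rd case: $H$ is finite.} Let $\alpha\in H^i(F(U))$, and let $\ell$ be a prime
number. The finite \'etale $F$-scheme of Sylow $\ell$-subgroups of $H$ has degree prime
to $\ell$. Hence there is a Sylow $\ell$-subgroup $H'\subset H_{F'}$ defined over an
extension $F'/F$ of degree prime to $\ell$. By the second case, $U'=G_{F'}/H'$ is
acyclic over $F'$. Thus $q_1^*\alpha-q_2^*\alpha$ vanishes in
$H^i(F'(U'\times_{F'}U'))$.

The field $F'(U'\times_{F'}U')$ has degree $[F':F]\,[H:H']^2$ over $F(U\times U)$. By
Lemma \ref{lem:inj}(2), the class $q_1^*\alpha-q_2^*\alpha$ is killed by an integer
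prime to $\ell$. Since $\ell$ is arbitrary, this class is zero. So $U$ is acyclic by
Proposition \ref{prop:two-points}.

\emph{4th case: $H$ is arbitrary.} Apply Lemma \ref{lem:devissage} to the identity
component $N$ of $H$, using Lemma \ref{lem:connected} and the third case.\qed
\end{para}

\section{General applications}\label{sec:appl}

\subsection{Higher direct images}

\begin{thm}\label{thm:vanishing}
Let $f\colon Y\to S=\Spec R$ be a regular family. Assume that its generic fiber $X$
is acyclic and that $\chi(X,\sO_X)=1$. Then $H^0(Y,\sO_Y)=R$, and $H^i(Y,\sO_Y)=0$ for
all $i>0$.
\end{thm}

\begin{proof}
The variety $X$ is smooth and $f$ is a flat model of it. Let $\alpha\in H^i(Y,\sO_Y)$,
and set
\[
\beta=\tr(\alpha,\sO_Y)\in H^i(S,\sO_S),\qquad\alpha'=\alpha-f^*\beta.
\]
By \eqref{eq:constant}, the class $\alpha'$ vanishes in $H^i(K(X))$. Hence there is a
projective birational morphism $\pi\colon Y'\to Y$ with $\pi^*\alpha'=0$. Since $Y$ is
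regular, the sheaf $\sO_{Y'}$ is $Y$-perfect, and $R\pi_*\sO_{Y'}$ has rank one.
Property (T3) for $\pi$ gives
\[
\alpha'=\tr(\pi^*\alpha',\sO_{Y'})=0.
\]
Thus $f^*\colon H^i(S,\sO_S)\to H^i(Y,\sO_Y)$ is surjective. It is injective by (T3)
for $f$. As $S$ is affine, the statement follows.
\end{proof}

\begin{para}\label{para:proofs}
\emph{Proof of Theorems \ref{thm:intro-C1} and \ref{thm:intro-main}.}
The assertions are local on $S$, so we may assume $S=\Spec R$. By Theorem
\ref{thm:vanishing} it suffices to see that $X$ is acyclic and that
$\chi(X,\sO_X)=1$.

For Theorem \ref{thm:intro-C1}, acyclicity follows from Lemma \ref{lem:closure}(2) and
Theorem \ref{thm:criterion}.

For Theorem \ref{thm:intro-main}, the variety $X_r$ is acyclic by Theorem
\ref{thm:hom}, Corollary \ref{cor:surfaces} and Corollary \ref{cor:permanence}(1).
Hence $X$ is acyclic by Corollary \ref{cor:permanence}(2). Moreover $X_r$ is
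rationally connected by \cite[Cor.~1.3]{GHS03}. Therefore so is $X$, and
$\chi(X,\sO_X)=1$. The assertion about the fibers follows by base change, since $f$ is
flat.\qed
\end{para}

\begin{cor}\label{cor:low}
Let $f\colon Y\to S$ be a regular family with rationally connected generic fiber $X$.
Assume that $\dim X\le2$, or that $X$ is a threefold birational over $K$ to a conic
bundle over a surface or to a del Pezzo fibration over a curve. Then
$Rf_*\sO_Y=\sO_S$.
\end{cor}

\begin{proof}
A smooth projective rationally connected curve is a conic, hence a homogeneous space.
A rationally connected surface is geometrically rational. In the threefold case the
base of the fibration is rationally connected. So Theorem \ref{thm:intro-main} applies
in each case.
\end{proof}

\subsection{Special fibers}

\begin{cor}
Let $f\colon Y\to S$ be as in Theorem \ref{thm:intro-C1} or Theorem
\ref{thm:intro-main}, and let $s\in S$.
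\begin{enumerate}
\item We have $R\Gamma(Y_s,\sO_{Y_s})=k(s)$.
\item If $k(s)$ has characteristic $p>0$, then the geometric fiber satisfies
$H^i_{\textup{\'et}}(Y_{\bar s},\Z/p)=0$ for all $i>0$.
\item If $S$ is the spectrum of a complete local ring with closed point $s$, then
$\Pic(Y)\to\Pic(Y_s)$ is bijective.
\end{enumerate}
\end{cor}

\begin{proof}
Statement (1) is base change, and (2) follows from (1) and the Artin--Schreier
sequence. By (1), a line bundle on $Y_s$ lifts uniquely to each infinitesimal
neighborhood of $Y_s$ in $Y$. Thus (3) follows from Grothendieck's existence theorem.
\end{proof}

\begin{cor}\label{cor:smooth}
Let $R$ be a discrete valuation ring with fraction field $K$ of characteristic zero
and residue field $k$. Let $Y$ be a smooth projective $R$-scheme such that
$Y_{\overline K}$ is connected and satisfies the hypothesis of Theorem
\ref{thm:intro-main} over $\overline K$. Then $H^i(Y_k,\sO)=0$ for all $i>0$.
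\end{cor}

\begin{proof}
The hypothesis holds over a finite extension $K'$ of $K$. Let $R'\subset K'$ be a
discrete valuation ring which dominates $R$ and has fraction field $K'$. Then $Y_{R'}$
is regular. Apply Theorem \ref{thm:intro-main} to it, and use flat base change for the
extension of residue fields.
\end{proof}

\section{Examples}\label{sec:examples}

The hypothesis of Theorem \ref{thm:intro-main} depends only on the stable birational
class of $X$. We list some cases in which it holds.

\subsection{Fibrations}
Severi--Brauer varieties, smooth quadrics of positive dimension, twisted flag
varieties and torsors under tori are homogeneous spaces. Hence the theorem covers all
towers built from these and from del Pezzo surfaces. It covers smooth cubic
hypersurfaces of dimension at least two, since projection from a general plane fibers
them in cubic surfaces.

It also covers the conic bundles of Artin and Mumford \cite{AM72}. Their geometric
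Brauer group has $2$-torsion, so no odd multiple of the diagonal decomposes, even over
$\overline K$. The classical argument therefore gives no information about their
reductions in characteristic $2$.

\subsection{Fields of invariants}
Let $V$ be a representation of a linear algebraic $K$-group $G$, not necessarily
connected. Let $X$ be a smooth projective variety with function field $K(V)^G$. Choose
an embedding $G\subset\GL_n$, and set
\[
X_1=\GL_n/G,\qquad X_2=(\GL_n\times V)/G.
\]
Then $X_1$ is a homogeneous space and $X_2$ is a vector bundle over it. By
Rosenlicht's theorem, after shrinking $V$ to a dense invariant open subset, the
geometric generic fiber of $V\dashrightarrow X$ is a $G$-orbit. The generic fiber of
$X_2\dashrightarrow X$ is then homogeneous under $\GL_n$. So Theorem
\ref{thm:intro-main} applies to $X$.

For every prime $p$, Saltman \cite{Sal84} found finite $p$-groups $G$ for which
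$X_{\overline K}$ has nonzero $p$-torsion in its Brauer group. Thus in every residue
characteristic the theorem includes varieties for which the decomposition of the
diagonal does not help.

\subsection{Enriques surfaces}
In Theorem \ref{thm:intro-C1} one cannot replace $C_1$ fields by algebraically closed
fields. A non-classical Enriques surface in characteristic $2$ has $H^1(\sO)\ne0$, and
it lifts to characteristic zero \cite{Lie15}. The generic fiber $X$ of a lift satisfies
$\chi(X,\sO_X)=1$, and $A_0(X_E)=0$ for every algebraically closed field $E$, by
\cite{BKL76}.

\end{document}
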